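\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newcommand{\sect}[1]{\section{#1}\setcounter{equation}{0}}
\numberwithin{equation}{section}
\newcommand{\Di}{\mathbb{D}}
\newcommand{\Co}{\mathbb{C}}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{C}[Th]{Corollary}
\newtheorem{R}[Th]{Remark}
\newtheorem{Prop}[Th]{Proposition}

\begin{document}
\title[Carleson's Condition in Uniform Algebras]{Carleson's Interpolation Condition in Uniform Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\rho$ be the Gleason distance of a dual uniform algebra. We prove that Carleson's condition $\inf_j\prod_{k\ne j}\rho(x_j,x_k)>0$ does not imply that $(x_j)$ is interpolating. This answers a question going back to Berndtsson, Chang and Lin. The implication fails for $H^\infty$ on the unit ball of $c_0$ and on an open Riemann surface, and in polydisks it admits no bound independent of the dimension. We also find the correct substitute: separation together with $\sup_j\sum_{k\ne j}(1-\rho(x_j,x_k))^p<\infty$ implies interpolation in all dual uniform algebras if and only if $p\le\frac12$.
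\end{abstract}

\maketitle

\sect{Introduction}
This paper deals with interpolating sequences for algebras of bounded holomorphic functions and their abstract counterparts. By a {\em dual uniform algebra} on a set $X$ we mean a weak$^*$ closed subalgebra $A\subset\ell^\infty(X)$ containing the constants. The basic examples are the algebras $H^\infty(X)$, where $X$ is a complex manifold or the open unit ball of a complex Banach space. A finite or infinite sequence $Z=(x_j)$ of distinct points of $X$ is {\em interpolating} if for any bounded sequence $(c_j)$ there is $f\in A$ with $f(x_j)=c_j$ for all $j$. In this case, by the open mapping theorem, the {\em interpolation constant}
\[
M(Z):=\sup_{|c_j|\le 1}\ \inf\{\|f\|\,:\,f\in A,\ f(x_j)=c_j\ \text{for all}\ j\}
\]
is finite.

Recall that the {\em Gleason distance} on $X$ is
\[
\rho(x,y):=\sup\{|f(x)|\,:\,f\in A,\ \|f\|\le 1,\ f(y)=0\}.
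\]
For $H^\infty$ on the unit disk $\Di$ this is the pseudohyperbolic metric. For the polydisk $\Di^d$ it is the maximum of the pseudohyperbolic distances between the coordinates. We say that $Z$ satisfies {\em Carleson's condition} if
\begin{equation}\label{carl}
\delta(Z):=\inf_j\prod_{k\ne j}\rho(x_j,x_k)>0 .
\end{equation}
The following results are known.
\begin{itemize}
\item[(1)] In $\Di$, condition \eqref{carl} is necessary and sufficient for interpolation (Carleson \cite{C}).
\item[(2)] It is sufficient in the Euclidean ball of $\Co^d$ (Berndtsson \cite{Be}), and also in the ball of a Hilbert space (see \cite{GGL}).
\item[(3)] It is sufficient in $\Di^d$, where $M(Z)$ is bounded in terms of $\delta(Z)$ and $d$ (Berndtsson, Chang and Lin \cite{BCL}).
\end{itemize}

Theorem (1) underlies Hoffman's description \cite{H} of the Gleason parts of $H^\infty(\Di)$. Since \eqref{carl} makes sense in any uniform algebra, one may ask whether its sufficiency is a general fact. This leads to the question, going back to \cite{BCL}, whether the bound in (3) can be made independent of $d$. Galindo, Lindstr\"om and Miralles \cite{GLM} showed that if \eqref{carl} is sufficient for $H^\infty$ on the unit ball of $c_0$, then it is sufficient in every dual uniform algebra. For a recent discussion of the problem see Maletzki \cite{M}.

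We show that the answer is negative. In Section 2 we exhibit explicit sets of $N$ points in a polydisk, with $\delta(Z)$ as close to $1$ as we wish, whose interpolation constants are at least $c\sqrt N/\log^2N$. In Section 3 we prove an upper bound valid in all dual uniform algebras. It shows that these examples are extremal up to the logarithm and that the right general condition involves $\sqrt{1-\rho}$ in place of $1-\rho$. In Section 4 we transfer the counterexample to an open Riemann surface and to a domain in $\Co^3$.

The construction bears some resemblance to Brudnyi's proof \cite{Br} that the set of trivial Gleason parts of $H^\infty(\Di)$ is totally disconnected. There the disk is cut along a contour, and one exploits the fact that values chosen independently on the resulting pieces still define an analytic function. Here we replace a contour in $\Di$ by a fine totally disconnected (in fact, finite) subset, and attach an independently chosen analytic disk to each of its points. The subset is dense enough to retain the maximum principle. At the same time, the independent choices produce functions that separate points almost twice as well, in the hyperbolic metric, as the Schwarz lemma allows in the bidisk.

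Two borrowed ideas should be mentioned. Requiring analyticity in one variable at a time, in a fixed order, is familiar from the theory of Hardy martingales \cite{Gar}. Assembling a surface from finite pieces with growing constants follows the scheme of Cole's counterexample to the corona theorem, see \cite[Ch.~4]{G}.

\sect{Interpolation Constants of Polydisks are Unbounded}
Fix an integer $N\ge 2$ and a number $T\ge 6$, and set
\[
s:=\tanh\tfrac T2,\qquad d:=\tfrac12N(N-1).
\]
We label the coordinates of $\Di^d$ by the pairs $(j,k)$, $1\le j<k\le N$, and define $x_1,\dots,x_N\in\Di^d$ by
\begin{equation}\label{points}
(x_l)_{jk}:=\begin{cases}\ \ s,& l=j,\\ -s,& l=k,\\ \ \ 0&\text{otherwise.}\end{cases}
\end{equation}
For $j\ne k$ we then have
\begin{equation}\label{dist}
\rho(x_j,x_k)=\rho(s,-s)=\tanh T>1-2e^{-2T}.
\end{equation}

\begin{Th}\label{te1}
Every $f\in H^\infty(\Di^d)$ satisfies
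\begin{equation}\label{main}
\sum_{l=1}^N|f(x_l)-f(0)|\le 3T^2e^T\|f\| .
\end{equation}
\end{Th}
The constant in \eqref{main} does not depend on $N$. It is roughly $e^T$, whereas \eqref{dist} involves $e^{2T}$.

\begin{proof}
Put
\[
L:=T+2\log T,\qquad r:=\tanh\tfrac L2 .
\]
\begin{Lm}\label{le1}
There are holomorphic maps $a,b:\Di\to\Di$ such that
\[
a(0)=0,\quad a(r)=s,\quad b(0)=-s,\quad\text{and}\quad \rho(a(\zeta),b(\zeta))\le r\quad\text{for all}\quad\zeta\in\Di .
\]
\end{Lm}
\begin{proof}
We identify $\Di$ with the strip $|{\rm Im}\,w|<\pi/2$ by means of $\zeta=\tanh(w/2)$. The hyperbolic metric becomes $|dw|/\cos({\rm Im}\,w)$, and two points at hyperbolic distance $D$ have $\rho=\tanh(D/2)$. The points $r$ and $\pm s$ correspond to $L$ and $\pm T$. In the strip we set
\[
a(w):=\alpha w,\qquad b(w):=\alpha w-T,\qquad\text{where}\quad\alpha:=T/L .
\]
The three equalities are clear. Join $a(w)$ to $b(w)$ by two vertical segments and a segment of the real axis. Since $\cos(\alpha\pi/2)\ge 1-\alpha=(2\log T)/L$, the hyperbolic length of this path is at most
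\[
T+2\int_0^{\alpha\pi/2}\frac{dy}{\cos y}\le T+2\log\frac{2}{\cos(\alpha\pi/2)}\le T+2\log\frac{L}{\log T}.
\]
For $T\ge 6$ we have $L\le T\log T$, so this length does not exceed $L$.
\end{proof}

Let $\tau:=r^{1/2}$ and $\beta:=r^{1/4}$, so that $r<\tau<\beta<1$. By Cauchy's estimates there is a finite subset $\Lambda$ of the contour $|\zeta|=\tau$ such that
\begin{equation}\label{net}
\max_{|\zeta|\le\tau}|h(\zeta)|\le\max_{\Lambda}|h|+\frac1{4N}
\end{equation}
for every holomorphic function $h$ on $\{|\zeta|<\beta\}$ with $|h|\le 2^N$.

For $1\le n\le N$, by a {\em disk of level $n$} we mean a subset of $\Di^N$ of the form
\[
\{(\lambda_1,\dots,\lambda_{n-1},\zeta,\sigma_{n+1},\dots,\sigma_N)\,:\,|\zeta|<\beta\},\qquad \lambda_i\in\Lambda,\quad\sigma_i\in\{0,r\}.
\]
Let $Y$ be the union of all these disks. A function on $Y$ is called {\em holomorphic} if it is holomorphic on each of them. Denote by $y_l\in Y$ the point whose $l$-th coordinate is $r$ and whose other coordinates are $0$.

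\begin{Lm}\label{le2}
If $f$ is holomorphic on $Y$ and $|f|\le 1$, then
\[
\sum_{l=1}^N|f(y_l)-f(0)|\le 3T^2e^T .
\]
\end{Lm}
\begin{proof}
Let $t_0:=(1-r)/4$, and note that $t_0\le(1-\tau)/2$. Suppose that $h$ is holomorphic on $\{|\zeta|<\tau\}$ and $|h|\le 1$. Since $r/\tau=\tau$, the Schwarz--Pick lemma gives
\[
|h(r)-h(0)|\le\frac{\tau(1-|h(0)|^2)}{1-\tau|h(0)|}\le\frac{2(1-|h(0)|)}{1-\tau}.
\]
Hence, by homogeneity, for all bounded holomorphic $h$ and all {\em complex} $t$ with $|t|\le t_0$,
\begin{equation}\label{onestep}
|(1-t)h(0)+th(r)|\le\sup_{|\zeta|<\tau}|h(\zeta)| .
\end{equation}

Fix $t_1,\dots,t_N\in\Co$ with $|t_i|\le t_0$, and put $c_i(0):=1-t_i$, $c_i(r):=t_i$. For $0\le n\le N$ define
\[
g_n(\zeta_1,\dots,\zeta_n):=\sum_{\sigma_{n+1},\dots,\sigma_N\in\{0,r\}}\Bigl(\prod_{i>n}c_i(\sigma_i)\Bigr)f(\zeta_1,\dots,\zeta_n,\sigma_{n+1},\dots,\sigma_N),
\]
where $\zeta_1,\dots,\zeta_{n-1}\in\Lambda$ and $|\zeta_n|<\beta$. Thus $g_N=f$, and $g_0$ is a number. Let $B_n:=\max_{\Lambda^n}|g_n|$ for $n\ge1$, and $B_0:=|g_0|$.

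For $n\ge 1$ and $\lambda\in\Lambda^{n-1}$, the function $h:=g_n(\lambda,\cdot)$ is a linear combination of restrictions of $f$ to disks of level $n$. So it is holomorphic and bounded by $2^N$. Moreover,
\[
g_{n-1}(\lambda)=(1-t_n)h(0)+t_nh(r).
\]
By \eqref{onestep} and \eqref{net} we get $B_{n-1}\le B_n+\frac1{4N}$. Since $B_N\le 1$, it follows that $|g_0|\le\frac54$.

Now regard $g_0$ as a polynomial in $t_1,\dots,t_N$. Its derivative in $t_l$ at the origin is $f(y_l)-f(0)$. Choose unimodular $\omega_l$ with $\omega_l(f(y_l)-f(0))\ge 0$ and substitute $t_l=t_0\omega_lz$, $|z|\le 1$. Cauchy's estimate for the derivative in $z$ at $0$ yields
\[
\sum_{l=1}^N|f(y_l)-f(0)|\le\frac5{4t_0}=\frac{5}{1-r}=\frac52(1+e^L)\le 3e^L=3T^2e^T .\qedhere
\]
\end{proof}

It remains to map $Y$ into $\Di^d$. By Lemma \ref{le1}, for each $\lambda\in\Lambda$ separately we can choose a holomorphic map $\varphi_\lambda:\Di\to\Di$ with
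\[
\varphi_\lambda(0)=a(\lambda),\qquad\varphi_\lambda(r)=b(\lambda).
\]
Let $e_\lambda$ be a polynomial equal to $1$ at $\lambda$ and to $0$ at the other points of $\Lambda$. Define holomorphic functions on $\Di^2$ by
\[
\Phi_0(\zeta,\xi):=\Bigl(1-\frac\xi r\Bigr)a(\zeta)+\frac\xi r\,b(\zeta),\qquad
\Phi(\zeta,\xi):=\Phi_0(\zeta,\xi)+\sum_{\lambda\in\Lambda}e_\lambda(\zeta)\bigl(\varphi_\lambda(\xi)-\Phi_0(\lambda,\xi)\bigr).
\]
Then $\Phi(\cdot,0)=a$, $\Phi(\cdot,r)=b$ and $\Phi(\lambda,\cdot)=\varphi_\lambda$ for $\lambda\in\Lambda$. Therefore
\begin{equation}\label{cross}
|\Phi(\zeta,\xi)|<1\qquad\text{whenever}\quad\zeta\in\Lambda\quad\text{or}\quad\xi\in\{0,r\}.
\end{equation}
Consider the holomorphic map
\begin{equation}\label{W}
W:\Di^N\to\Co^d,\qquad W_{jk}(\zeta_1,\dots,\zeta_N):=\Phi(\zeta_j,\zeta_k),\quad j<k .
\end{equation}
Let $j<k$. On a disk of level $n$ we have $\zeta_j\in\Lambda$ if $j<n$, and $\zeta_k\in\{0,r\}$ if $j\ge n$. So \eqref{cross} shows that $W$ maps the closure of $Y$ into $\Di^d$. Since
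\[
\Phi(0,0)=0,\qquad\Phi(r,0)=s,\qquad\Phi(0,r)=-s,
\]
we have $W(0)=0$ and $W(y_l)=x_l$. Applying Lemma \ref{le2} to $f\circ W$ with $\|f\|\le1$, we obtain \eqref{main}.
\end{proof}

To pass from \eqref{main} to interpolation constants, we note that for $n\ge 2$, $\omega=e^{2\pi i/n}$ and any $c\in\Co$,
\begin{equation}\label{roots}
\sum_{l=1}^n|\omega^l-c|\ge\Bigl|\sum_{l=1}^n\bar\omega^{\,l}(\omega^l-c)\Bigr|=n .
\end{equation}

\begin{C}\label{cor1}
For each $\delta\in(0,1)$ there is $c>0$ with the following property. For all large $N$ the polydisk of dimension $d=\frac12N(N-1)$ contains a set $Z$ of $N$ points such that
\[
\delta(Z)\ge\delta\qquad\text{and}\qquad M(Z)\ge\frac{c\sqrt N}{\log^2N}\ge\frac{c\,d^{1/4}}{\log^2d}.
\]
In particular, the bound in the theorem of Berndtsson, Chang and Lin cannot be independent of the dimension.
\end{C}
\begin{proof}
Define $T$ by $2Ne^{-2T}=1-\delta$, and let $Z$ be the set \eqref{points}. By \eqref{dist}, $\delta(Z)\ge 1-2Ne^{-2T}=\delta$. Interpolating the $N$-th roots of unity, we get from \eqref{main} and \eqref{roots}
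\[
M(Z)\ge\frac{N}{3T^2e^T}=\frac{1}{3T^2}\sqrt{\frac{(1-\delta)N}{2}} .
\]
Finally, $T\le\log N$ for large $N$.
\end{proof}

\begin{R}
{\rm The independence of the choices $\varphi_\lambda$ is essential. If they were slices of one holomorphic map $\Di^2\to\Di$ equal to $a$ and $b$ on $\Di\times\{0\}$ and $\Di\times\{r\}$, the Schwarz lemma would give $\rho(s,-s)\le r$. This means $2T\le L$, which is false.}
\end{R}

\sect{The Critical Exponent is $\frac12$}
For a sequence $Z=(x_j)$ and $p>0$ we set
\[
\sigma_p(Z):=\sup_j\sum_{k\ne j}(1-\rho(x_j,x_k))^p .
\]
The sequence is {\em separated} if $\inf_{j\ne k}\rho(x_j,x_k)>0$. Condition \eqref{carl} holds if and only if $Z$ is separated and $\sigma_1(Z)<\infty$.

\begin{Th}\label{te2}
Let $A$ be a dual uniform algebra on $X$, and let $Z\subset X$ be a separated sequence with $\sigma_{1/2}(Z)<\infty$. Then $Z$ is interpolating and
\[
M(Z)\le\frac{8\,(1+\sigma_{1/2}(Z))}{\delta(Z)} .
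\]
\end{Th}
\begin{proof}
Since $\sigma_1\le\sigma_{1/2}$, we have $\delta:=\delta(Z)>0$. By weak$^*$ compactness of the balls of $A$, it suffices to treat finite $Z$. Let $m:=\lfloor\sigma_{1/2}(Z)\rfloor+1$. Choose numbers $\rho_{jk}=\rho_{kj}$ in $(0,\rho(x_j,x_k))$ such that for all $j$
\[
\sum_{k\ne j}\sqrt{1-\rho_{jk}}\le m\qquad\text{and}\qquad\prod_{k\ne j}\rho_{jk}\ge0.9\,\delta .
\]
Define $s_{jk}\in(0,1)$ by $\rho_{jk}=2s_{jk}/(1+s_{jk}^2)$. Then
\begin{equation}\label{half}
1-s_{jk}\le\sqrt{2(1-\rho_{jk})}.
\end{equation}
For $j<k$ take $g\in A$ with $\|g\|\le1$, $g(x_j)=\rho_{jk}$ and $g(x_k)=0$, and put
\[
\psi_{jk}:=\frac{g-s_{jk}}{1-s_{jk}g}\in A,\qquad\psi_{kj}:=-\psi_{jk}.
\]
For all $j\ne k$ we then have $\|\psi_{jk}\|\le 1$, $\psi_{jk}(x_j)=s_{jk}$ and $\psi_{jk}(x_k)=-s_{jk}$.

Partition the indices into $m$ classes, possibly empty, and write $k\sim j$ if $k\ne j$ are in the same class. Choose the partition that minimizes $\sum_j\sum_{k\sim j}\sqrt{1-\rho_{jk}}$. Moving a single index to another class cannot decrease this sum, so
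\begin{equation}\label{class}
\sum_{k\sim j}\sqrt{1-\rho_{jk}}\le 1\qquad\text{for all}\quad j .
\end{equation}
Define
\[
u_{jk}:=\Bigl(\frac{1+\psi_{jk}}2\Bigr)^2,\qquad h_j:=\prod_{k\sim j}u_{jk}\cdot\prod_{k\ne j}\frac{\psi_{jk}+s_{jk}}{1+s_{jk}\psi_{jk}} .
\]
Clearly, $h_j(x_k)=0$ for $k\ne j$. We have $u_{jk}(x_j)\ge 4^{-(1-s_{jk})}$, because $1-x\ge4^{-x}$ on $[0,\frac12]$. Hence \eqref{half} and \eqref{class} imply
\[
h_j(x_j)\ge 4^{-\sqrt2}\cdot 0.9\,\delta\ge\delta/8 .
\]

Next, fix $x\in X$. By the parallelogram identity, $|u_{jk}(x)|+|u_{kj}(x)|\le 1$. So in each class there is a random tournament, with independent games, in which $j$ beats $k$ with probability at least $|u_{jk}(x)|$. At most one player in a class wins all of its games. Thus the sum of $\prod_{k\sim j}|u_{jk}(x)|$ over the indices $j$ of one class is at most $1$, and $\sum_j|h_j(x)|\le m$. It follows that for $|c_j|\le1$ the function $\sum_jc_jh_j/h_j(x_j)$ takes the values $c_j$ and has norm at most $8m/\delta$.
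\end{proof}

\begin{C}\label{cor2}
Fix $\delta\in(0,1)$. Let $M_N$ be the supremum of $M(Z)$ over all dual uniform algebras and all $N$-point sets $Z$ with $\delta(Z)\ge\delta$. Then for large $N$
\[
c\,\frac{\sqrt N}{\log^2N}\le M_N\le C\sqrt N,
\]
where $c,C>0$ depend only on $\delta$.
\end{C}
\begin{proof}
The lower bound is Corollary \ref{cor1}. For the upper bound, $\sigma_1(Z)\le\log(1/\delta)$, so $\sigma_{1/2}(Z)\le\sqrt{N\log(1/\delta)}$ by the Cauchy--Schwarz inequality. Now apply Theorem \ref{te2}.
\end{proof}

We turn to infinite counterexamples. Let us say that an infinite sequence $Z=(x_j)$ has {\em property} $(*)$ if it is separated,
\[
\lim_{j\to\infty}\sum_{k\ne j}(1-\rho(x_j,x_k))^p=0\qquad\text{for every}\quad p>\tfrac12,
\]
and $Z$ is not a finite union of interpolating sequences. Such a sequence satisfies \eqref{carl}. In fact, the products in \eqref{carl} tend to $1$.

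For $n\ge1$ put
\[
T_n:=n+5,\qquad N_n:=\lceil T_n^3e^{T_n}\rceil,\qquad\eta_n:=4^{-n}(N_1+\dots+N_n)^{-2}.
\]
\begin{Lm}\label{le3}
Let $A$ be a dual uniform algebra on $X$. Suppose that sets $Z_n\subset X$ of $N_n$ points satisfy the following conditions:
\begin{itemize}
\item[(a)] $1-\rho(x,y)\le 3e^{-2T_n}$ for distinct $x,y\in Z_n$;
\item[(b)] $1-\rho(x,y)\le\eta_n$ for $x\in Z_n$, $y\in Z_m$, $m<n$;
\item[(c)] for each $f\in A$ and each $n$ there is $c\in\Co$ such that
\[
\sum_{x\in Z_n}|f(x)-c|\le 4T_n^2e^{T_n}\|f\|.
\]
\end{itemize}
Then $Z:=\bigcup_nZ_n$ has property $(*)$.
\end{Lm}
\begin{proof}
Separation is clear. For $x\in Z_n$ and $p>\frac12$, conditions (a) and (b) give
\[
\sum_{y\in Z\setminus\{x\}}(1-\rho(x,y))^p\le N_n(3e^{-2T_n})^p+2^{-n}+\sum_{m>n}2^{-m},
\]
which tends to $0$ as $n\to\infty$. Suppose that $Z$ is a union of $q$ interpolating sequences with constants less than $M$. For large $n$ one of them contains $N'\ge N_n/q\ge 2$ points of $Z_n$. Interpolate the $N'$-th roots of unity at these points. By (c) and \eqref{roots}, $N_n/q\le4T_n^2e^{T_n}M$. Hence $T_n\le 4qM$ for all large $n$, a contradiction.
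\end{proof}

\begin{Th}\label{te3}
Let $E$ be a complex Banach space that contains $(1+\varepsilon)$-isomorphic copies of $\ell^\infty_n$ for all $n$ and all $\varepsilon>0$, for instance $E=c_0$. Then the open unit ball $B_E$ contains a sequence having property $(*)$ for $H^\infty(B_E)$.
\end{Th}
\begin{proof}
Assume that $Z_1,\dots,Z_{n-1}$ have been chosen. Let $x_l\in\Di^d$ be the points \eqref{points} for $N=N_n$ and $T=T_n$. For a small $\varepsilon>0$ take a linear map $J:\ell^\infty_{d+1}\to E$ with $(1-\varepsilon)\|z\|\le\|Jz\|\le\|z\|$, and set
\[
Z_n:=\{J(x_l,1-\varepsilon)\,:\,1\le l\le N_n\}\subset B_E .
\]
Condition (c) of Lemma \ref{le3} follows from Theorem \ref{te1} applied to $z\mapsto f(J(z,1-\varepsilon))$.

By the Hahn--Banach theorem there are functionals $F_1,\dots,F_{d+1}\in E^*$ of norm at most $1$ with $F_i(Jz)=(1-\varepsilon)z_i$. Each of them satisfies $\rho(x,y)\ge\rho(F_i(x),F_i(y))$ on $B_E$. For small $\varepsilon$, the first $d$ functionals and \eqref{dist} give (a). The last one equals $(1-\varepsilon)^2$ on $Z_n$. On the earlier sets its modulus is bounded by the largest norm of their points, which is less than $1$ and independent of $\varepsilon$. This gives (b) for small $\varepsilon$.
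\end{proof}

If $p\le\frac12$, then $\sigma_{1/2}\le\sigma_p$. So Theorems \ref{te2} and \ref{te3} yield

\begin{C}\label{cor3}
Let $p>0$. The following conditions are equivalent:
\begin{itemize}
\item[(1)] in every dual uniform algebra, each separated sequence with $\sigma_p(Z)<\infty$ is interpolating;
\item[(2)] the same holds in $H^\infty(B_{c_0})$;
\item[(3)] $p\le\frac12$.
\end{itemize}
In particular, Carleson's condition is not sufficient for interpolation in $H^\infty(B_{c_0})$.
\end{C}

\begin{R}
{\rm We do not know whether the factor $\log^2N$ in Corollary \ref{cor2} can be removed. In our proof it comes from the term $2\log T$ in the definition of $L$.}
\end{R}

\sect{Carleson's Theorem Fails on a Riemann Surface}
The failure of \eqref{carl} is not confined to large dimensions, because the set $Y$ of Section 2 is a curve. In the Appendix we remove its singularities and obtain the following statement. As usual, a function on a compact bordered Riemann surface is called holomorphic if it is holomorphic on a slightly larger surface.

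\begin{Prop}\label{pr1}
For $N\ge2$ and $T\ge 6$ there are a connected compact bordered Riemann surface $S$, a holomorphic map $W:S\to\Di^d$ and interior points $p_0,\dots,p_N\in S$ such that
\begin{equation}\label{sep}
1-\rho(W(p_j),W(p_k))<3e^{-2T},\qquad 1\le j<k\le N,
\end{equation}
and every bounded holomorphic function $f$ on the interior of $S$ satisfies
\begin{equation}\label{mainS}
\sum_{l=1}^N|f(p_l)-f(p_0)|\le4T^2e^T\|f\| .
\end{equation}
\end{Prop}

We also use Bishop's version of Mergelyan's theorem \cite{Bi}. Let $K$ be a compact subset of an open Riemann surface whose complement has no relatively compact components. Then each function continuous on $K$ and holomorphic in its interior is a uniform limit on $K$ of functions holomorphic on the surface.

\begin{Th}\label{te4}
There is a connected open Riemann surface $X$ containing a sequence with property $(*)$ for $H^\infty(X)$.
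\end{Th}
\begin{proof}
Let $S_n$ and $W_n$ be given by Proposition \ref{pr1} for $N=N_n$ and $T=T_n$, and let $Z_n:=\{p_1,\dots,p_{N_n}\}\subset S_n$. We construct connected compact bordered surfaces $D_n\supset S_1\sqcup\dots\sqcup S_n$, each lying in the interior of the next. Each $D_n$ carries a finite family $\mathcal F_n$ of holomorphic functions of modulus less than $1$.

Let $D_1:=S_1$, and let $\mathcal F_1$ consist of the components of $W_1$. Given $D_{n-1}$, enlarge $D_{n-1}$ and $S_n$ slightly and join them by a strip. In the resulting open surface connect $D_{n-1}$ to $S_n$ by a smooth arc $\gamma$ that meets them only at its endpoints, transversally to the boundaries. The complement of $K:=D_{n-1}\cup\gamma\cup S_n$ has no relatively compact components. On the disconnected set $D_{n-1}\sqcup S_n$ consider
\begin{itemize}
\item[(i)] the functions of $\mathcal F_{n-1}$, extended by $0$ to $S_n$;
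\item[(ii)] the components of $W_n$, extended by $0$ to $D_{n-1}$;
\item[(iii)] the locally constant function equal to $1-\eta_n/2$ on $S_n$ and to $0$ on $D_{n-1}$.
\end{itemize}
Extend each of them continuously to $\gamma$, keeping the modulus less than $1$. Then approximate them on $K$, within some $\varepsilon_n>0$, by functions holomorphic on the open surface. These approximants form $\mathcal F_n$. If $\varepsilon_n$ is small, they have modulus less than $1$ on a connected compact bordered neighbourhood $D_n$ of $K$.

By \eqref{sep}, any two points of $Z_n$ are sent by one of the functions (ii) to points of $\Di$ with $1-\rho<3e^{-2T_n}$. The function (iii) sends a point of $Z_n$ and a point of an earlier set $Z_m$ to points with $1-\rho<\eta_n$. These are finitely many strict inequalities for each $n$. So we can let $\varepsilon_n$ decrease fast enough that $\sum\varepsilon_n<\infty$ and each inequality survives the sum of all subsequent errors.

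Put $X:=\bigcup_nD_n$. The successive approximants of each function converge uniformly on every $D_n$ to an element of the closed unit ball of $H^\infty(X)$. These limits give conditions (a) and (b) of Lemma \ref{le3}. Condition (c) follows from \eqref{mainS} by restriction to $S_n$.
\end{proof}

\begin{C}\label{cor4}
There is a pseudoconvex domain $\Omega\subset\Co^3$ containing a sequence with property $(*)$ for $H^\infty(\Omega)$.
\end{C}
\begin{proof}
Every open Riemann surface embeds as a closed complex submanifold of $\Co^3$. By the Docquier--Grauert theorem, such a submanifold is a holomorphic retract of a Stein neighbourhood (see \cite[Ch.~2, 3]{F} for both facts). Let $\Omega$ be a connected neighbourhood of this kind for $X$. The restriction $H^\infty(\Omega)\to H^\infty(X)$ maps the unit ball onto the unit ball. So the two algebras have the same Gleason distance on $X$ and the same interpolating sequences in $X$.
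\end{proof}

\begin{R}
{\rm The surfaces $S_n$ have handles, and the argument gives no counterexample among plane domains.}
\end{R}

\sect{Appendix: Opening the Nodes of $Y$}
\begin{proof}[Proof of Proposition \ref{pr1}]
We keep the notation of Section 2 and set
\[
P(\zeta):=\prod_{\lambda\in\Lambda}(\zeta-\lambda),\qquad Q(\zeta):=\zeta(\zeta-r).
\]
These polynomials have simple roots and no common root. For $t\in\Co$ let
\[
S_t:=\{\zeta\in\Co^N\,:\,\max_i|\zeta_i|\le\beta,\quad P(\zeta_i)Q(\zeta_{i+1})=t\ \text{ for }\ 1\le i<N\}.
\]
Then $S_0$ is the closure of $Y$. Indeed, the closure of $Y$ clearly lies in $S_0$. Conversely, if $\zeta\in S_0$ and $n$ is the first index with $\zeta_n\notin\Lambda$ (or $n=N$ if there is none), the equations successively force $\zeta_{n+1},\dots,\zeta_N\in\{0,r\}$.

Two different disks of $Y$ can meet only if their levels are $n$ and $n+1$ for some $n$. They then meet at one point, with $\zeta_n\in\Lambda$ and $\zeta_{n+1}\in\{0,r\}$. We call such points {\em nodes}. The points $y_0:=0,y_1,\dots,y_N$ lie on disks of level $1$ and are not nodes. The curve $Y$ is connected by induction on $N$: each of its slices $\zeta_1=\lambda$, $\lambda\in\Lambda$, is the analogous curve in $N-1$ variables, and it meets every disk of level $1$.

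By compactness, $S_t$ lies in any given neighbourhood of $S_0$ when $t$ is small. We describe it locally.

Near a point of a closed disk of level $n$ that is not a node, we have $Q(\zeta_{i+1})\ne0$ for $i<n$ and $P(\zeta_i)\ne 0$ for $n\le i<N$. So the equations determine $\zeta_{n-1},\dots,\zeta_1$ and $\zeta_{n+1},\dots,\zeta_N$ successively as holomorphic functions of $\zeta_n$ and $t$. Here $S_t$ is a graph over the disk, and its boundary lies over the circle $|\zeta_n|=\beta$.

Near a node between levels $n$ and $n+1$, all equations except the $n$-th determine the other coordinates as holomorphic functions of $\zeta_n$, $\zeta_{n+1}$ and $t$. In the local coordinates $u=P(\zeta_n)$, $v=Q(\zeta_{n+1})$, the remaining equation is $uv=t$. For $t\ne0$ it defines an annulus joining the two branches.

Thus for small $t\ne0$ the set $S_t$ is a connected compact bordered Riemann surface. Let $p_l^t\in S_t$ be the point of the graph over $y_l$, so that $p_l^t\to y_l$ as $t\to0$. The map $W$ of \eqref{W} is holomorphic on $\Di^N$, sends $S_0$ into $\Di^d$, and sends $y_l$ to $x_l$ for $l\ge1$. Hence for small $t$ it maps $S_t$ into $\Di^d$, and \eqref{sep} holds by \eqref{dist}.

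Suppose that \eqref{mainS} fails for functions $f_t$ of norm $1$ along a sequence $t\to0$. Regard $f_t$, through the graphs, as a function on the disks of $Y$ away from the nodes. By Montel's theorem a subsequence converges locally uniformly on each disk with its nodes removed. The limit $f$ is bounded by $1$, so it extends holomorphically to each whole disk.

At a node, fix a small $\varepsilon>0$. The mean values of $f_t$ over the circles $|u|=\varepsilon$ and $|v|=\varepsilon$ of the annulus $uv=t$ are equal, since both are the constant term of its Laurent series. In the limit, the two extensions of $f$ have the same value at the node. So $f$ is a holomorphic function on $Y$ with $|f|\le1$ and
\[
\sum_{l=1}^N|f(y_l)-f(0)|\ge4T^2e^T,
\]
contrary to Lemma \ref{le2}. Therefore $S:=S_t$ and $p_l:=p_l^t$ have the required properties for all small $t\ne0$.
\end{proof}

\end{document}
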